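\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{localthm}[lemma]{Local theorem}
\newtheorem{globalthm}[lemma]{Global theorem}
\newtheorem{defn}[lemma]{Definition}
\newcommand{\parbf}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Continuity of intrinsic volumes\\of Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that all intrinsic volumes are Gromov--Hausdorff continuous on closed
Riemannian manifolds of fixed dimension with a fixed lower bound on sectional
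curvature. This settles Alesker's continuity conjecture for smooth noncollapsed
limits. The Lipschitz--Killing measures themselves converge, and the limit may
have mild singularities.

For curvature bounded above, we bound the total variation of these measures in
terms of dimension, injectivity radius, and volume.
\end{abstract}

\section*{Introduction}

\parbf{Intrinsic volumes.}
Let $M$ be a Riemannian manifold of dimension $m\ge2$ with metric $g$ and
curvature tensor $R$. For $0\le 2k\le m$, its \emph{Lipschitz--Killing measure}
is the signed measure
\[
\mu_k^M=\frac{[R^kg^{m-2k}]}{(2\pi)^k\,k!\,(m-2k)!}\cdot\vol .
\]
The numerator is a polynomial of degree $k$ in $R$; see 1.A. If $M$ is closed,
the total mass of $\mu_k^M$ is the \emph{intrinsic volume} $V_{m-2k}(M)$. Up to
constants, these are the coefficients in Weyl's tube formula \cite{W}. Thus
$V_m$ is the volume, $4\pi V_{m-2}$ is the integral of scalar curvature, and
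$V_0$ is the Euler characteristic.

Semyon Alesker \cite{Al}, in a joint project with Anton Petrunin, conjectured
that intrinsic volumes are bounded in terms of dimension, diameter, and a lower
bound on sectional curvature. He also conjectured how they behave in
Gromov--Hausdorff limits. In the absence of collapse they should be continuous.

Three of the intrinsic volumes are understood. For the volume see \cite{BGP},
and for the Euler characteristic see \cite{Gr,Ya}. Petrunin \cite{P2} proved
that $V_{m-2}$ is bounded. Its continuity was proved by Grigory Perelman for
Lipschitz convergence \cite[Appendix B]{P1}, and by Nina Lebedeva and Petrunin
\cite{LP} for all noncollapsing sequences. For the other intrinsic volumes,
starting with $V_1$ of a $5$-manifold, I know of no earlier proof of
boundedness or continuity, even when the limit is smooth. (The convergence
theorem of \cite{CMS} covers all $k$, but it concerns approximation by fat
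triangulations.)

There are two obstacles. For $k\ge2$ the integral of $|R|^k$ need not stay
bounded, so weak convergence of $R$ gives no direct information about $\mu_k$.
For $k\ge3$, positive sectional curvature does not even determine the sign of
$\mu_k$ \cite{Ge}.

Call a point $p$ of an $m$-dimensional Alexandrov space \emph{blunt} if its
space of directions $\Sigma_p$ contains $m+1$ directions with pairwise angles
$>\pi/2$. Blunt points form an open set that contains all regular points.

\begin{localthm}\label{local}
Let $M_n$ be complete Riemannian $m$-manifolds with $\sec\ge\kappa$ that
converge to an $m$-dimensional Alexandrov space $X$ in the pointed
Gromov--Hausdorff sense. Fix $k\le m/2$.
\begin{enumerate}
\item[(a)] Suppose $p_n\to p\in X$, and either $p$ is blunt or
$\vol\Sigma_p>\frac12\vol\mathbb S^{m-1}$. Then for some $r>0$ the total
variations $|\mu_k^{M_n}|(B(p_n,r))$ are bounded.
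\item[(b)] On the set of blunt points, $\mu_k^{M_n}$ weakly converges to a
locally finite signed measure that depends only on $X$.
\end{enumerate}
\end{localthm}

\begin{globalthm}\label{global}
Let $M_n$ be closed Riemannian $m$-manifolds with $\sec\ge\kappa$ that
Gromov--Hausdorff converge to a closed Riemannian $m$-manifold $M$. Then for
every $k$ the measures $\mu_k^{M_n}$ have bounded total variation and weakly
converge to $\mu_k^M$. Moreover,
\[
V_{m-2k}(M_n)-V_{m-2k}(M)=O\bigl(d_{GH}(M_n,M)^{1/(m+2)}\bigr).
\]
\end{globalthm}

The local theorem also defines all intrinsic volumes of a compact noncollapsed
limit whose points are blunt. For an upper curvature bound we prove boundedness
with no condition on the singularities of the limits; see Section~\ref{above}.
Alesker's conjectures for collapsing sequences, and for limits with sharp
singularities, are not settled here.

\parbf{About the proofs.}
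The guiding idea comes from Petrunin's work on polyhedral approximations
\cite{P1}. The cone of curvature tensors with nonnegative sectional curvature
is dual to the cone generated by the curvature tensors of convex hypersurfaces.
Both cones are $\mathrm{GL}(m)$-invariant. Hence a tensor with $\sec\ge0$ is
controlled by its scalar curvature with respect to \emph{any} positive form
$s$, however eccentric. We use this to dominate $R$, at each point, by the
curvature tensor of a convex hypersurface with second fundamental form $s$. All
Lipschitz--Killing densities are then bounded by the Gauss--Kronecker curvature
$\det s$. It remains to choose $s$ so that $\int\det s$ is bounded.

To do so, we map a small ball into $\RR^N$ by concave functions. The image is
an affine relative of the convex submanifolds of \cite{P1}. Its normals with
positive coordinates fill an open set in $\RR^N$. On this set, the scalar
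curvature of $R$ with respect to the second fundamental form is a sum of
derivatives of bounded functions. This gives an estimate that is linear in $R$
and survives further convex bending of the image. Bending by a solution of a
Monge--Amp\`ere equation turns it into the required nonlinear estimate.
Continuity follows by joining two metrics by a segment.

Concave charts and the construction of concave functions are due to Perelman
\cite{Pe}. The map from normals to points is a barycenter map, as in
\cite{BCG}, and identity \eqref{identity} resembles Abreu's formula \cite{Ab}.
Gaining integrability from a Monge--Amp\`ere test function is Denis Serre's
method for divergence-free positive tensors \cite{S}. The resulting estimates
are analogous to the Chern--Levine--Nirenberg inequalities \cite{CLN}.

\section{Notation and preliminaries}

\parbf{1.A. Double forms.}
Let $T$ be an $m$-dimensional vector space with scalar product $g$. A
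\emph{double form} of degree $j$ is an element of
$\Lambda^jT^*\otimes\Lambda^jT^*$. Double forms are multiplied by taking wedge
products in both factors. If $\omega$ has degree $m$, set
$[\omega]=\omega(e_1,\dots,e_m;e_1,\dots,e_m)$ for a $g$-orthonormal basis.
Determinants of bilinear forms are also computed in such a basis.

A symmetric bilinear form $s$ has degree $1$, and a curvature tensor has degree
$2$. In particular,
\[
s^2(\xi,\eta;\xi,\eta)=2\bigl(s(\xi,\xi)\,s(\eta,\eta)-s(\xi,\eta)^2\bigr),
\]
so a hypersurface with second fundamental form $s$ has curvature tensor
$\frac12s^2$. For curvature tensors, $P\le Q$ will always mean that
$P(\xi,\eta;\xi,\eta)\le Q(\xi,\eta;\xi,\eta)$ for all $\xi,\eta$. This order
does not involve $g$.

For a positive definite form $s$, choose an $s$-orthonormal basis $e_\alpha$
and set
\[
\Sc_sQ=\sum_{\alpha,\beta}Q(e_\alpha,e_\beta;e_\alpha,e_\beta),
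\qquad
\cL(Q,s)=(1+\Sc_sQ)\cdot\det s .
\]
Note that $\Sc_sQ\cdot\det s=\frac2{(m-2)!}[Qs^{m-2}]$.

Suppose $Q\ge0$ and $s_1,\dots,s_{m-2}\ge0$. Then $[Qs_1\cdots s_{m-2}]\ge0$.
Indeed, by linearity we may assume that $s_i=\ell_i\otimes\ell_i$. The bracket
is then a nonnegative multiple of the sectional curvature of $Q$ on a plane in
$\bigcap\ker\ell_i$. This is a form of the duality in \cite[1.E]{P1}. It implies
that
\begin{equation}\label{monotone}
\cL(Q,s)\le\lambda^m\cL(Q,s')\qquad
\text{if } Q\ge0,\quad 0<s\le\lambda s',\quad\lambda\ge1 .
\end{equation}

\parbf{1.B. Domination by convex hypersurfaces.}
For a curvature tensor $Q\ge0$ and a positive definite form $t$, set
\[
\cG(Q,t)=\inf\{\,\det s : s\ge t,\ s^2\ge Q\,\}.
\]
This function is upper semicontinuous: if $s$ is admissible for $(Q,t)$, then
$(1+\eps)s$ is admissible for all nearby pairs.

\begin{lemma}\label{algebra}
\textup{(a)} Let $P_1,\dots,P_i$ be curvature tensors between $-(Q+t^2)$ and
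$Q+t^2$. Let $h_1,\dots,h_j$ be symmetric forms between $-t$ and $t$, where
$2i+j=m$. Then
\[
\bigl|[P_1\cdots P_ih_1\cdots h_j]\bigr|\le C(m)\cdot\cG(Q,t).
\]
\textup{(b)} If $s\ge t$, then $\cG(Q,t)\le(1+\Sc_sQ)^m\det s$.
\end{lemma}

\begin{proof}
(a) Take an admissible $s$. With respect to the scalar product $s$, the tensors
$P_1,\dots,P_i$ have sectional curvatures in $[-4,4]$. By polarization, all
factors have bounded components in an $s$-orthonormal basis, and so does their
product. Passing to a $g$-orthonormal basis multiplies it by $\det s$.

(b) Since $Q\ge0$, its sectional curvatures with respect to $s$ do not exceed
$\Sc_sQ$. Hence $(1+\Sc_sQ)\,s$ is admissible.
\end{proof}

\parbf{1.C. Concave frames.}
Let $p$ be a point of a complete Riemannian manifold, $L\ge1$, and
$0<r\le\frac14$.

\begin{defn}
An $(L,r)$-frame at $p$ is a smooth map
$F=(f_1,\dots,f_N)\colon B(p,4r)\to\RR^N$ with $N\le L$ and $F(p)=0$ such that
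\begin{enumerate}
\item[(i)] $|\nabla f_i|\le L$ and $A_i:=-\Hess f_i\ge g$ for every $i$;
\item[(ii)] $\max_i df_i(\xi)\ge1/L$ for every unit tangent vector $\xi$.
\end{enumerate}
\end{defn}

Condition (ii) says that at each point the convex hull of the gradients
contains the ball of radius $1/L$ about the origin. The image of $F$ lies in
$[-L,L]^N$. We write $S=\sum_iA_i$. A frame remains a frame if $L$ is increased
or $r$ is decreased.

\begin{lemma}\label{frames}
Let $b_1,\dots,b_N$ be smooth functions on $B(p,r_0)$ such that $b_i(p)=0$,
$|\nabla b_i|\le2$, $\Hess b_i\le Kg$ with $K\ge0$, and
$\max_idb_i(\xi)\ge\eps>0$ for all unit $\xi$. Then the functions
\[
f_i=b_i+\tfrac{\eps}{8N}\sum_j(b_j-\Lambda b_j^2)
\]
form an $(L,r)$-frame for some $\Lambda,L,r$ that depend only on
$N,K,\eps,r_0$.
\end{lemma}

\begin{proof}
Take $4r=\min\{r_0,1,\frac1{4\Lambda}\}$. Then $0\le1-2\Lambda b_j\le2$ on
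$B(p,4r)$. Therefore $|\nabla f_i-\nabla b_i|\le\eps/2$ and
\[
\Hess f_i\le\bigl((1+\tfrac\eps4)K-\tfrac{\eps^3}{4N}\Lambda\bigr)\,g .
\]
It remains to choose $\Lambda$ large.
\end{proof}

\parbf{1.D. Two quoted results.}
The first is the periodic Monge--Amp\`ere equation. For any smooth positive
$\mathbb Z^m$-periodic function $\theta$ with mean $1$, there is a smooth
periodic $\varphi$ such that $\psi=\frac12|y|^2+\varphi$ is convex and
$\det\psi''=\theta$. Here $\psi''$ is the Euclidean Hessian. This is Yau's
theorem \cite{Y} for a flat complex torus; by uniqueness, the solution does not
depend on the imaginary coordinates. Periodicity and $\partial_i^2\varphi\ge-1$
give $|\partial_i\varphi|\le1$. Rescaling and approximating from above, we get
the following.

\begin{lemma}\label{MA}
Let $\theta\colon[-L,L]^m\to[0,\infty)$ be upper semicontinuous, with
$\int\theta\le1$. Then there is a smooth convex function $\psi$ on $\RR^m$ with
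$\det\psi''\ge\theta$ and $|\nabla\psi|\le C(m,L)$ on $[-L,L]^m$.
\end{lemma}

The second is the smoothing of Greene and Wu \cite[Section 2]{GW}. Suppose
$\dist_q$ has second derivative at most $K$ along unit-speed geodesics near a
compact set that does not contain $q$. Then near this set it is a uniform limit
of smooth functions $b^j$ with $\Hess b^j\le(K+1)g$.

If $x_j\to x$, then by semiconcavity the vectors $\nabla b^j(x_j)$ are bounded,
and their partial limits are supergradients of $\dist_q$ at $x$. By the first
variation formula, such a limit is a convex combination of vectors $-\eta$,
where $\eta$ is the direction of a shortest path from $x$ to $q$.

\section{Proofs}

In each proof, $c$ and $C$ denote positive constants that depend only on the
parameters listed in the statement. On a manifold with $\sec\ge-1$ we set
$Q=\frac12g^2+R$. If instead $\sec\le1$, we set $Q=\frac12g^2-R$. In both cases
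we say that the manifold has a \emph{one-sided bound}, and we have
\begin{equation}\label{Q}
Q\ge0,\qquad -(Q+g^2)\le R\le Q+g^2 .
\end{equation}

\begin{prop}\label{linear}
Let $F$ be an $(L,r)$-frame at $p$ in a manifold with a one-sided bound. Let
$\psi$ be a smooth function defined near the image of $F$, with $\psi''\ge0$
and $|\nabla\psi|\le L$ on this image. Then for any continuous field of forms
$s$ with $0<s\le S+F^*\psi''$ we have
\[
\int_{\bar B(p,r)}\cL(Q,s)\le C(m,L,r).
\]
\end{prop}

\begin{proof}
The function $f_{N+1}=(L+1)\sum_if_i-\psi\circ F+\psi(0)$ has bounded gradient,
and
\[
-\Hess f_{N+1}=\sum_i(L+1-\partial_i\psi)A_i+F^*\psi''\ge S+F^*\psi''.
\]
Add it to the frame and increase $L$. By \eqref{monotone}, it is now sufficient
to treat the case $s=S$.

\smallskip\noindent\textit{The space of normals.}
For $a\in(0,\infty)^N$ set $f_a=\sum a_if_i$ and $S_a=\sum a_iA_i$. Let
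$\Omega$ be the set of $a$ for which $f_a$ has a critical point $\sigma(a)$ in
$B(p,2r)$. This point is nondegenerate. It is unique, since shortest paths
between points of $B(p,2r)$ stay in $B(p,4r)$, where $f_a$ is strictly concave.
So $\Omega$ is open and $\sigma$ is smooth.

Write $\partial_i=\partial/\partial a_i$ and $X_i=\partial_i\sigma$.
Differentiating the equation $df_a=0$, we get $S_a(X_i,\cdot)=df_i$. Thus, for
an $S_a$-orthonormal basis $e_\alpha$ at $\sigma(a)$,
\begin{equation}\label{X}
X_i=\sum_\alpha df_i(e_\alpha)\,e_\alpha .
\end{equation}

The form $H=\sum df_i\otimes df_i$ lies between $cg$ and $Cg$. Define vector
fields $u_i$ by $H(u_i,\cdot)=df_i$. They are bounded by $C$, and
\begin{equation}\label{u}
\sum_idf_i(\xi)\,u_i=\xi,\qquad
\sum_idf_i(\xi)\,\nabla_\eta u_i=\Gamma(\xi,\eta):=\sum_iA_i(\xi,\eta)\,u_i .
\end{equation}
The second identity is the covariant derivative of the first.

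\smallskip\noindent\textit{An identity on $\Omega$.}
Regard $u_i$ as fields along $\sigma$, and let $\nabla_i$ be the covariant
derivative in $a_i$. By \eqref{X} and \eqref{u},
\begin{gather*}
W:=\sum_i\nabla_iu_i=\sum_\alpha\Gamma(e_\alpha,e_\alpha),\qquad
\sum_{i,j}\langle\nabla_iu_j,\nabla_ju_i\rangle
=\sum_{\alpha,\beta}|\Gamma(e_\alpha,e_\beta)|^2,\\
\Sc_{S_a}R=\sum_{i,j}R(X_i,X_j;u_i,u_j)
=\sum_{i,j}\langle\nabla_i\nabla_ju_j-\nabla_j\nabla_iu_j,\,u_i\rangle .
\end{gather*}
The Leibniz rule gives
\begin{align*}
\sum_{i,j}\langle\nabla_i\nabla_ju_j,u_i\rangle
&=\sum_i\partial_i\langle W,u_i\rangle-|W|^2,\\
\sum_{i,j}\langle\nabla_j\nabla_iu_j,u_i\rangle
&=\sum_{i,j}\partial_i\partial_j\langle u_i,u_j\rangle
-\sum_j\partial_j\langle W,u_j\rangle
-\sum_{i,j}\langle\nabla_iu_j,\nabla_ju_i\rangle .
\end{align*}
Therefore
\begin{equation}\label{identity}
\Sc_{S_a}R=-\sum_{i,j}\partial_i\partial_j\langle u_i,u_j\rangle
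+2\sum_i\partial_i\langle W,u_i\rangle
+\sum_{\alpha,\beta}|\Gamma(e_\alpha,e_\beta)|^2-|W|^2 .
\end{equation}
If all $a_i\ge\frac12$, then $0\le A_i\le2S_a$, and so
$|A_i(e_\alpha,e_\beta)|\le2$. At such $a$, the vectors
$\Gamma(e_\alpha,e_\beta)$ and $W$ are bounded by $C$.

\smallskip\noindent\textit{Integration.}
Let $Z$ be the set of $a\in\Omega\cap[1,1+L^3]^N$ with
$\sigma(a)\in\bar B(p,r)$. By (ii), at each point $-\sum\nabla f_i$ is a
combination of the gradients with coefficients in $[0,L^3]$. Hence
$\sigma(Z)=\bar B(p,r)$.

If $a\in Z$ and $x=\sigma(a)$, then $f_a\le f_a(x)-r^2/8$ at distance $r/2$
from $x$. So there is $\delta=\delta(L,r)\in(0,\frac16)$ such that for
$|a'-a|<3\delta$ the maximum of $f_{a'}$ on $\bar B(x,r/2)$ is attained inside.
That is, the $3\delta$-neighborhood of $Z$ lies in $\Omega$.

Choose a smooth $\chi\ge0$ with $\|\chi\|_{C^2}\le C$ that equals $1$ on the
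$\delta$-neighborhood of $Z$ and is supported in its $2\delta$-neighborhood.
Multiply \eqref{identity} by $\chi$ and integrate by parts. This gives
$|\int\chi\Sc_{S_a}R\,da|\le C$. Since $S_a\ge g/2$ on the support of $\chi$,
it follows that
\begin{equation}\label{da}
\int\chi\cdot(1+\Sc_{S_a}Q)\,da\le C .
\end{equation}

The integrand is nonnegative. By \eqref{X}, $\sigma$ is a submersion with
Jacobian $\sqrt{\det H}/\det S_a\le C/\det S_a$. Its fiber over
$x\in\bar B(p,r)$ is open in a linear subspace of dimension $N-m$, and it
contains a $\delta$-ball of this subspace on which $\chi=1$. On this ball
$S\le2S_a$, so $\cL(Q,S)\le2^m\cL(Q,S_a)$. Now apply the coarea formula to
\eqref{da}.
\end{proof}

The next proposition exploits the freedom in the choice of $\psi$.

\begin{prop}\label{nonlinear}
Let $E$ be a compact set in a Riemannian $m$-manifold. Let $F$ be a smooth map
from a neighborhood of $E$ to $[-L,L]^N$, with $N\le L$ and
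$|\xi|/L\le|dF(\xi)|\le L^2|\xi|$. Let $P\ge0$ be a continuous field of
curvature tensors on $E$, and $t>0$ a continuous field of forms. Suppose that
\[
\int_E\cL(P,\,t+F^*\psi'')\le K
\]
for every smooth convex $\psi$ on $\RR^N$ with $|\nabla\psi|\le1$ on
$[-L,L]^N$. Then
\[
\int_E\cG(P,t)\le C(m,L)\cdot K^m .
\]
\end{prop}

\begin{proof}
Write $\cG=\cG(P,t)$ and $J=\int_E\cG$. The number $J$ is finite, and we may
assume that it is positive.

For an $m$-element set of indices $I$, let $F_I$ be the corresponding part of
$F$. By the Cauchy--Binet formula, the compact sets
$E_I=\{x\in E:|\det d_xF_I|\ge c\}$ cover $E$. Set
\[
\theta_I(y)=\max\{\,\cG(x)/J : x\in E_I,\ F_I(x)=y\,\},
\]
with $\max\emptyset=0$. This function is upper semicontinuous, and
$\int\theta_I\le C$ by the area formula. Lemma~\ref{MA} provides a convex
$\psi_I$ with $\det\psi_I''\ge\theta_I$ and $|\nabla\psi_I|\le C$ on the cube.

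Let $\psi(y)=c\sum_I\psi_I(y_I)$, with $c$ so small that $|\nabla\psi|\le1$ on
$[-L,L]^N$. The form $s=t+F^*\psi''$ satisfies $\det s\ge c\,\cG/J$ on $E$.
By Lemma~\ref{algebra}(b),
\[
\cL(P,s)\ge\cG^{1/m}(\det s)^{1-1/m}\ge c\,J^{1/m-1}\,\cG .
\]
Integrating, we get $K\ge c\,J^{1/m}$.
\end{proof}

Apply the two propositions with $P=Q$ and $t=g$. Together with \eqref{Q} and
Lemma~\ref{algebra}(a), they show that if $M$ has a one-sided bound and an
$(L,r)$-frame at $p$, then
\begin{equation}\label{variation}
|\mu_k^M|(B(p,r))\le C\int_{\bar B(p,r)}\cG(Q,g)\le C(m,L,r).
\end{equation}

\begin{proof}[Proof of part (a) of the local theorem]
After rescaling, $\kappa=-1$. By \eqref{variation}, we only need frames at
$p_n$, for large $n$, with parameters independent of $n$. For a point $q\in X$,
let $q^n\in M_n$ denote points that converge to $q$.

Suppose $p$ is blunt. Choose $q_0,\dots,q_m$ with comparison angles
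$\tilde\angle q_ipq_j>\frac\pi2+2\eps$ for $i\ne j$. By Toponogov's theorem,
there is $r_0>0$ with the following property. For large $n$ and
$x\in\bar B(p_n,r_0)$, any shortest paths from $x$ to $q_i^n$ and $q_j^n$ make
an angle $>\frac\pi2+\eps$. Let $b_i$ be a smoothing of $\dist_{q_i^n}$,
shifted so that $b_i(p_n)=0$. By 1.D and compactness, any sufficiently fine
smoothing satisfies
\[
|\nabla b_i|\le2,\qquad\Hess b_i\le Kg,\qquad
\langle\nabla b_i,\nabla b_j\rangle\le-\tfrac12\sin\eps\quad(i\ne j)
\]
on $B(p_n,r_0)$, with $K$ independent of $n$. Any $m+1$ vectors in $\RR^m$ with
pairwise negative products span a simplex with the origin in its interior. By
compactness, $\max_idb_i(\xi)\ge c(m,\eps)$ for all unit $\xi$.
Lemma~\ref{frames} now gives the frames; note that they consist of $m+1$
functions.

Suppose $\vol\Sigma_p>\frac12\vol\mathbb S^{m-1}$. Let $q_1,q_2,\dots$ be dense
in $X\setminus\{p\}$. We claim that the following holds for some $N$ and all
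large $n$. For every unit vector $\xi$ at a point $x\in B(p_n,\frac1N)$ there is
$i\le N$ such that all shortest paths from $x$ to $q_i^n$ make an angle
$\ge\frac\pi2+\frac1N$ with $\xi$. (We consider only $x$ distinct from
$q_1^n,\dots,q_N^n$.) Given the claim, 1.D and Lemma~\ref{frames} apply on a
smaller ball as before.

If the claim fails for every $N$, a diagonal limit and Toponogov's theorem give
points $\eta_i$ in a closed hemisphere of $\mathbb S^{m-1}$ with
$\angle(\eta_i,\eta_j)\ge\tilde\angle q_ipq_j$. Let the points $q_i$ approach
$p$ in prescribed directions, and take a diagonal limit again. We obtain a
distance-noncontracting map from a countable dense subset of $\Sigma_p$ to the
hemisphere. Its inverse extends to a $1$-Lipschitz map from a compact subset of
the hemisphere onto $\Sigma_p$. This contradicts the assumption on volume.
\end{proof}

\parbf{Concave charts.}
Let $(f_0,\dots,f_m)$ be an $(L,r)$-frame at $p$ with $m+1$ functions, and let
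$y=(f_1,\dots,f_m)$. Take distinct $x,x'\in B(p,2r)$ with $f_0(x')\ge f_0(x)$,
and let $\xi$ be a direction from $x$ to $x'$. By (ii), $df_i(\xi)\le-1/L$ for
some $i$. By concavity, $f_i(x')\le f_i(x)-|xx'|/L$. Hence $i\neq0$ and
\[
|y(x)-y(x')|\ge|xx'|/L .
\]
So $y$ is a smooth bi-Lipschitz chart on $B(p,2r)$. The image of $B(p,r)$
contains the Euclidean ball $\BB_\rho$ about the origin, where $\rho=r/L$. We
regard $g$ and the distance $d$ as defined on $\BB_\rho$.

Write $f_0=-\Psi(y)$. The numbers $1,\partial_1\Psi,\dots,\partial_m\Psi$ are
proportional to the barycentric coordinates of the origin in the simplex of
gradients. Therefore
\[
c\le\partial_i\Psi\le C,\qquad
\Psi''=A_0+\sum_{i\ge1}\partial_i\Psi\cdot A_i\ge cS\ge cg .
\]
The Christoffel symbols of the chart are $\Gamma^i=A_i$. It follows that
\begin{equation}\label{Gamma}
|\Gamma(\xi,\eta)|^2\le C\,\Psi''(\xi,\xi)\,\Psi''(\eta,\eta).
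\end{equation}

Now let $\tilde M$ be a second manifold with such an $(L,r)$-frame. It defines
$\tilde g$, $\tilde d$, $\tilde\Psi$ on the same ball $\BB_\rho$. Set
$r_1=\rho/(8\sqrt m\,L)$ and $\rho_1=r_1/(2L)$. In both manifolds,
\begin{equation}\label{radii}
\bar\BB_{\rho_1}\subset y(B(p,r_1)),\qquad y(B(p,4r_1))\subset\BB_{\rho/2}.
\end{equation}

\begin{prop}\label{compare}
There are $\eps_0,C>0$, depending only on $m,L,r$, with the following property.
Suppose $M$ and $\tilde M$ have one-sided bounds, and
$|d-\tilde d|\le\eps^{m+2}$ on $\BB_\rho\times\BB_\rho$ for some
$\eps\in(0,\eps_0]$. Then
\[
\Bigl|\int\varphi\,d\mu_k^M-\int\varphi\,d\mu_k^{\tilde M}\Bigr|
\le C\,\eps\,\|\varphi\|_{C^2}
\]
for every smooth function $\varphi$ supported in $\BB_{\rho_1}$.
\end{prop}

The tensors $g$ and $\tilde g$ need not be uniformly close. We will see that
their difference is small relative to the Hessian of a Lipschitz convex
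function, and this is enough.

\begin{proof}
Set $\delta=\eps^{m+1}$. For small $\eps_0$, all curves and balls used below
lie in $\BB_\rho$.

\smallskip\noindent\textit{Step 1: the metric tensor and the distance.}
Fix $z\in\bar\BB_{\rho_1}$ and a Euclidean unit vector $\xi$. Let
$G(z)=g_z(\xi,\xi)$ and
\[
\tau(z)=\frac{\Psi(z+\delta\xi)+\Psi(z-\delta\xi)-2\Psi(z)}\delta
=\delta\int_{-1}^1(1-|\lambda|)\,\Psi''_{z+\lambda\delta\xi}(\xi,\xi)\,d\lambda .
\]
Write $\tau=\tau(z)$; note that $0\le\tau\le C$. We claim that
\begin{equation}\label{step1}
\Bigl|G(z)-\frac{d(z-\delta\xi,z+\delta\xi)^2}{4\delta^2}\Bigr|\le C\tau .
\end{equation}

Let $\ell(\lambda)=z+\lambda\delta\xi$ for $|\lambda|\le1$. Let $\gamma$ be a
constant-speed shortest path with the same ends, and set $w=\gamma-\ell$. The
coordinates of $w$ are concave and vanish at $\pm1$, so they are nonnegative.
The convex function $\Psi\circ\gamma=-f_0\circ\gamma$ lies below its chord. The
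convex function $\Psi\circ\ell$ has the same chord and lies at most
$\tau\delta$ below it. Since $\partial_i\Psi\ge c$, we get
\[
c|w|\le\Psi\circ\gamma-\Psi\circ\ell\le\tau\delta .
\]
Set $w_0=w(0)$. By concavity, $|w'(0)|\le|w_0|\le C\tau\delta$. Computing the
speed of $\gamma$ at $\lambda=0$, we obtain \eqref{step1} with $G(z+w_0)$ in
place of $G(z)$.

To compare these two values, consider the parallelogram
$z+\lambda\delta\xi+\nu w_0$, where $|\lambda|\le\frac12$ and $0\le\nu\le1$.
Since $\Psi$ is Lipschitz, $\tau(z+\nu w_0)\le C\tau$. Hence, for each $\nu$ and
for each $\lambda$ respectively,
\[
\int\Psi''(\delta\xi,\delta\xi)\,d\lambda\le C\tau\delta,\qquad
\int\Psi''(w_0,w_0)\,d\nu\le C|w_0|\le C\tau\delta .
\]
Since $\partial_\eta G=2g(\Gamma(\eta,\xi),\xi)$, inequality \eqref{Gamma}
gives
\[
|\partial_\lambda G|\le\tfrac C\delta\,\Psi''(\delta\xi,\delta\xi),\qquad
|\partial_\nu G|\le\tfrac C\delta
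\bigl(\Psi''(\delta\xi,\delta\xi)+\Psi''(w_0,w_0)\bigr).
\]
So $G$ varies by at most $C\tau$ along the sides $\nu=0$ and $\nu=1$. By
averaging, the same holds along some segment $\lambda=\mathrm{const}$. This
proves \eqref{step1}.

\smallskip\noindent\textit{Step 2: the difference of the metrics.}
Choose a smooth probability density supported in $\BB_{3\delta}$ that is at
least $c\delta^{-m}$ on $\BB_{2\delta}$. Let $\Phi$ and $\tilde\Phi$ be its
convolutions with $\Psi$ and $\tilde\Psi$. They are convex and $C$-Lipschitz on
$\BB_{\rho/2}$.

We have $\tau(z)\le\tau(z+v)+C\eps$ for $|v|\le\eps\delta$. Averaging over $v$,
we get
\[
\tau(z)\le C\eps+\frac{C\delta}{(\eps\delta)^m}\int_{z+\BB_{2\delta}}\Psi''(\xi,\xi)
\le C\eps\bigl(1+\Phi''_z(\xi,\xi)\bigr).
\]
The same holds for $\tilde M$. The fractions in \eqref{step1} for $d$ and
$\tilde d$ differ by at most $C\eps^{m+2}/\delta=C\eps$. Therefore, on
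$\bar\BB_{\rho_1}$,
\begin{equation}\label{h}
-C\eps\,t\le\tilde g-g\le C\eps\,t,\qquad\text{where}\quad
t=(\Psi+\tilde\Psi+\Phi+\tilde\Phi)''.
\end{equation}

Let $\psi$ be a smooth convex function on $\RR^m$ with $|\nabla\psi|\le1$ on
$\BB_\rho$. Then $t+\psi''$ is the Hessian of a convex $C$-Lipschitz function
of $y$. By \eqref{radii}, Proposition~\ref{linear} with radius $r_1$ applies to
this form in both manifolds. The metrics $g$ and $\tilde g$ are comparable to
the Euclidean one, and $\Sc_s$ does not depend on the background metric. So
Proposition~\ref{nonlinear} applies to the identity map of the Euclidean ball
with $P=Q+\tilde Q$. It gives
\begin{equation}\label{mixed}
\int_{\BB_{\rho_1}}\cG(Q+\tilde Q,\,t)\le C .
\end{equation}

\smallskip\noindent\textit{Step 3: the segment of metrics.}
Set $h=\tilde g-g$ and $g_\lambda=g+\lambda h$ for $0\le\lambda\le1$.
Christoffel symbols of the first kind are linear in the metric. So by
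\eqref{Gamma}, $|\Gamma_\lambda(\xi,\eta)|\le C$ for $t$-unit vectors
$\xi,\eta$. In any chart,
\begin{align*}
R(\xi,\eta;\xi,\eta)={}&\partial_\xi\partial_\eta g(\xi,\eta)
-\tfrac12\partial_\xi^2g(\eta,\eta)-\tfrac12\partial_\eta^2g(\xi,\xi)\\
&+g(\Gamma(\xi,\eta),\Gamma(\xi,\eta))-g(\Gamma(\xi,\xi),\Gamma(\eta,\eta)).
\end{align*}
The first line is linear in the metric, and the second is bounded on
$t$-orthonormal pairs. Hence $R_\lambda-(1-\lambda)R-\lambda\tilde R$ lies
between $-Ct^2$ and $Ct^2$. Using \eqref{Q}, we obtain, for both signs,
\[
g_\lambda\le Ct,\qquad
\pm R_\lambda\le C(Q+\tilde Q+t^2),\qquad
\pm\Hess_{g_\lambda}\varphi\le C\|\varphi\|_{C^2}\,t .
\]

By Lemma~\ref{first}, the derivative in $\lambda$ of $\int\varphi\,d\mu_k$ is a
combination of the integrals of
\[
\varphi\,[hR_\lambda^kg_\lambda^{m-2k-1}]\qquad\text{and}\qquad
[\Hess_{g_\lambda}\varphi\cdot hR_\lambda^{k-1}g_\lambda^{m-2k}].
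\]
By \eqref{h} and Lemma~\ref{algebra}(a), both are at most
$C\eps\|\varphi\|_{C^2}\,\cG(Q+\tilde Q,t)$ in absolute value. It remains to
apply \eqref{mixed}.
\end{proof}

\begin{proof}[Proof of part (b) of the local theorem]
Let $p$ be blunt, and take $q_0,\dots,q_m$ as in the proof of (a). Let
$\delta_n\to0$ be positive numbers that bound the errors of the
Gromov--Hausdorff approximations on a large ball about $p$. Choose $p_n$,
$q_i^n$, and the smoothings with errors $O(\delta_n)$.

The resulting charts $y_n$ are $O(\delta_n)$-close to a map $y$ on
$B(p,2r)\subset X$, given by the formula of Lemma~\ref{frames} with unsmoothed
distances. The map $y$ is bi-Lipschitz, since the $y_n$ are uniformly
bi-Lipschitz. Its image contains $\BB_\rho$. Consequently, the distances that
$M_n$ and $X$ induce on $\BB_\rho$ differ by $O(\delta_n)$.

By Proposition~\ref{compare}, the integrals $\int\varphi\circ y_n\,d\mu_k^{M_n}$
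form a Cauchy sequence for every smooth $\varphi$ supported in $\BB_{\rho_1}$.
By \eqref{variation}, the total variations are bounded. So the measures weakly
converge near $p$ to a signed measure $\mu_k^X$, and
\begin{equation}\label{rate}
\int\varphi\circ y_n\,d\mu_k^{M_n}-\int\varphi\circ y\,d\mu_k^X
=O\bigl(\delta_n^{1/(m+2)}\bigr).
\end{equation}
A partition of unity gives weak convergence on the whole set of blunt points.
Two sequences that converge to $X$ can be merged into one, so the limit depends
only on $X$.
\end{proof}

\begin{proof}[Proof of the global theorem]
All points of $M$ are blunt. The local theorem and compactness give the bound
on total variation and weak convergence. The constant sequence $M,M,\dots$
shows that the limit is the usual measure $\mu_k^M$.

To get the rate, discard the manifolds isometric to $M$ and take $\delta_n$
proportional to $d_{GH}(M_n,M)$. If the points $q_i$ are chosen close to $p$,
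then the limit chart $y$ is smooth. So $M$ has a finite partition of unity of
the form $\varphi^j\circ y^j$, with $\varphi^j$ as in \eqref{rate}. On $M_n$ we
have $\sum_j\varphi^j\circ y^j_n=1+O(\delta_n)$. Sum \eqref{rate} over $j$ and
use the bound on total variation.
\end{proof}

\section{Curvature bounded above}\label{above}

Under an upper curvature bound, frames exist at every point. For $k=1$, the
first part of the next theorem is due to Tadashi Fujioka \cite{F}.

\begin{theorem}
Consider closed Riemannian $m$-manifolds with $\sec\le1$ and injectivity radius
at least $1$.
\begin{enumerate}
\item[(a)] If such a manifold $M$ has volume at most $v$, then
$|\mu_k^M|(M)\le C(m,v)$ for every $k$.
\item[(b)] If a sequence of such manifolds converges to a closed Riemannian
$m$-manifold, then all conclusions of Theorem~\ref{global} hold.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) By G\"unther's volume comparison, an $r$-separated set in $M$ has at most
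$C(m,v,r)$ points. Fix a maximal $\frac1{100}$-separated set. Given $p$, let
$q_1,\dots,q_N$ be its points with $\frac1{10}\le|pq_i|\le\frac3{10}$. The
functions $b_i=|pq_i|-\dist_{q_i}$ are smooth and concave on
$B(p,\frac1{100})$.

Let $\xi$ be a unit vector at a point $x$ of this ball. Some $q_i$ lies within
$\frac1{100}$ of $\exp_x(\xi/5)$. By the Rauch comparison,
$|\exp_x^{-1}q_i-\xi/5|\le\frac1{50}$, and so $db_i(\xi)\ge\frac12$.
Lemma~\ref{frames} gives an $(L,r)$-frame at $p$, with $L$ and $r$ depending
only on $m$ and $v$. Cover $M$ by a bounded number of $r$-balls and apply
\eqref{variation}.

(b) After rescaling, the limit $M$ satisfies the same bounds. Fix $p\in M$ and
unit vectors $\xi_0,\dots,\xi_m$ at $p$ with pairwise obtuse angles. Set
$q_i=\exp_p(\lambda\xi_i)$ and $\bar q_i=\exp_p(-\lambda\xi_i)$. For small
$\lambda,\eps>0$, the spherical comparison angles satisfy
$\tilde\angle\bar q_ipq_j<\frac\pi2-2\eps$ for $i\ne j$.

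Suppose $x_n\to p$. Extend the geodesic from $q_i^n$ to $x_n$ by length
$\lambda$. It remains minimizing. Geodesics in $M$ do not branch, so its new
end converges to $\bar q_i$. By angle comparison,
$\angle q_i^nx_nq_j^n>\frac\pi2+\eps$ for large $n$.

Thus the smooth concave functions $|p_nq_i^n|-\dist_{q_i^n}$ have uniformly
obtuse gradients on balls of a fixed radius about $p_n$. Lemma~\ref{frames}
turns them into frames with $m+1$ functions. The last two proofs of Section 2
now apply without change.
\end{proof}

\section{Problems}

\textit{Is the integral of $\cG(Q,g)$ bounded in terms of dimension and
diameter for all closed manifolds with $\sec\ge-1$?}
By Lemma~\ref{algebra}, this would imply Alesker's boundedness conjecture in
full. Frames of a fixed size are not enough to prove it. On a two-dimensional
cone of total angle less than $\pi$, every concave function is nonincreasing
along the rays from the tip, and this rules out condition (ii).

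\medskip

\textit{Is the limit measure determined by the limit space wherever frames
exist?} We proved this for frames with $m+1$ functions, which place two
manifolds in one chart. A positive answer would cover all points with
$\vol\Sigma_p>\frac12\vol\mathbb S^{m-1}$, and all limits of the manifolds of
bounded volume in Section~\ref{above}.

\appendix
\section{First variation of the Lipschitz--Killing measures}

The following computation is standard; for $\varphi=1$ see \cite{La}.

\begin{lemma}\label{first}
Let $g=g_\lambda$ be a smooth family of metrics, $h=\partial_\lambda g$, and
let $\varphi$ be a smooth function with compact support. Then
\begin{align*}
\frac d{d\lambda}\int\varphi\,[R^kg^{m-2k}]\,d\!\vol
={}&\frac{m-2k}2\int\varphi\,[hR^kg^{m-2k-1}]\,d\!\vol\\
&-\frac k2\int[\Hess\varphi\cdot hR^{k-1}g^{m-2k}]\,d\!\vol ,
\end{align*}
where a term with zero coefficient is omitted.
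\end{lemma}

\begin{proof}
Let $D$ and $D'$ be the covariant exterior derivatives in the first and the
second group of arguments. By the Bianchi identities, both annihilate $R$ and
$g$. By Stokes' theorem and the symmetry of the bracket, $[D\omega]$ and
$[D'\omega]$ integrate to zero for compactly supported $\omega$.

Identify the Euclidean bundles $(TM,g_\lambda)$ by the isometries $I_\lambda$
defined by $\partial_\lambda I=-\frac12h^\sharp I$. Apply this identification
to the second group of arguments. Double forms become differential forms with
values in a fixed exterior algebra bundle, and $[\omega]\,d\!\vol$ is the top
component of $\omega$.

In this picture the derivative of $g$ is $\frac12h$. The derivative of the
connection is the form
\[
(\xi;\eta,\zeta)\mapsto
\tfrac12\bigl(\nabla_\zeta h(\xi,\eta)-\nabla_\eta h(\xi,\zeta)\bigr)
=-\tfrac12D'h(\xi;\eta,\zeta).
\]
So the derivative of $R$ is $-\frac12DD'h$. Apply the Leibniz rule, integrate
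by parts twice, and use $D'D\varphi=\Hess\varphi$.
\end{proof}

\end{document}
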